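# The second term in the arithmetic Hilbert–Samuel theorem, and torsion asymptotics without positive curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be an ample line bundle on a complex manifold of dimension $n$. We determine the determinant of the $L^2$ metric on $H^0(L^k\otimes F)$ up to a factor $e^{o(k^n)}$, for continuous metrics on $L$ and for semipositive metrics of finite energy. The second term involves the entropy of the equilibrium measure, and is finite exactly when that entropy is finite. We deduce the asymptotics of holomorphic torsion up to $o(k^n)$ for every smooth metric on $L$. We also obtain an arithmetic Hilbert–Samuel theorem with error $o(k^n)$ for $L^2$ norms, sup norms and the number of small sections, and the next-order asymptotics of Fekete configurations in every dimension.

## 1. Introduction

### 1.1. Previous results

Bismut and Vasserot [BV] computed the holomorphic torsion of $L^k\otimes F$ up to $o(k^n)$, and Gillet and Soulé [GS] deduced the arithmetic Hilbert–Samuel theorem. Finski [Fi] proved a full expansion, whose logarithmic part was computed by Köhler [Kö]. Donaldson [Do] found the Mabuchi K-energy in the second term of the $L^2$ determinant. See also [Eu, LMMW]. These results concern smooth metrics of strictly positive curvature.

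Without that hypothesis, only the leading term, of order $k^{n+1}$, was known in general. It is due to Zhang [Zh] for semipositive metrics, to Berman and Boucksom [BB] for continuous metrics, and to Berman and Freixas i Montplet [BF] for finite-energy metrics. For torsion see [Be2]. Bergman measures converge in $L^1$ for smooth metrics [Be1], and weakly for metrics of full Monge–Ampère mass [BD].

More is known when $n=1$. Marinescu and Savale [MS] proved the Bismut–Vasserot formula for semipositive curvature vanishing to finite order. The next-order term for Coulomb gases and Fekete points was obtained in [SS, LS, BS], under regularity assumptions on the equilibrium measure.

Counting small sections requires the sup norm. The usual comparison with the $L^2$ norm, by Gromov's inequality, leaves an error $O(k^n\log k)$ even for positive metrics.

### 1.2. Notation

Let $X$ be a connected compact complex manifold of dimension $n\ge1$, and $(L,h_0)$ a Hermitian line bundle with $\omega=c_1(L,h_0)>0$. Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. The metric $h_0e^{-\varphi}$ has curvature $\omega_\varphi=\omega+dd^c\varphi$. Set $V=\int\omega^n$ and $\mathrm{MA}(u)=\omega_u^n/V$. For a smooth closed real $(1,1)$-form $\gamma$, set
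$$E(u)=\frac1{(n+1)V}\sum_{j=0}^n\int u\,\omega_u^j\wedge\omega^{n-j},\qquad E^\gamma(u)=\frac1V\sum_{j=0}^{n-1}\int u\,\gamma\wedge\omega_u^j\wedge\omega^{n-1-j},$$
$$J_\gamma=E^\gamma-\bar\gamma E,\qquad \bar\gamma=\frac nV\int\gamma\wedge\omega^{n-1}.$$
Let $\mathcal H$ be the set of smooth $\psi$ with $\omega_\psi>0$, and $\mathcal E^1$ the set of $\omega$-plurisubharmonic ($\omega$-psh) functions of finite energy. Write $P\varphi$ for the largest $\omega$-psh function below $\varphi$.

Fix a smooth Hermitian holomorphic vector bundle $(F,h_F)$ of rank $r$ and a smooth positive volume form $\mu$. Its Ricci form $\operatorname{Ric}\mu$ represents $c_1(X)$. Put
$$\alpha=\tfrac1rc_1(F,h_F)+\tfrac12\operatorname{Ric}\mu,\qquad \operatorname{Ent}(u)=\int\log\frac{\mathrm{MA}(u)}{\mu}\,\mathrm{MA}(u),$$
with $\operatorname{Ent}(u)=+\infty$ if $\mathrm{MA}(u)$ is not absolutely continuous.

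Let $H_k=H^0(X,L^k\otimes F)$ and $N=\dim H_k$. A weight $\varphi$ defines the Hermitian form $G_k(\varphi)(s)=\int|s|^2e^{-k\varphi}d\mu$ on $H_k$. Donaldson's functional and the Bergman measure are
$$\mathcal L_k(\varphi)=-\frac1{kN}\log\frac{\det G_k(\varphi)}{\det G_k(0)},\qquad \beta_k(\varphi)=\frac1N\sum_i|s_i|^2e^{-k\varphi}\mu,$$
where $(s_i)$ is an orthonormal basis for $G_k(\varphi)$.

### 1.3. Results

The results of [BB, BF] have the form $\mathcal L_k(\varphi)\to E(P\varphi)$. Our main theorem gives the next term.

**Theorem A.** *Let $\varphi$ be continuous, or let $\varphi\in\mathcal E^1$. Put $u=P\varphi$. Then, in $(-\infty,+\infty]$,*
$$\lim_{k\to\infty}k\big(\mathcal L_k(\varphi)-E(u)\big)=\tfrac12\big(\operatorname{Ent}(u)-\operatorname{Ent}(0)\big)+J_\alpha(u).$$
*If $\operatorname{Ent}(u)<\infty$, the relative entropy of $\mathrm{MA}(u)$ with respect to $\beta_k(\varphi)$ tends to $0$. In particular $\beta_k(\varphi)\to\mathrm{MA}(u)$ in total variation.*

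For $F=K_X$ with the metric induced by $\mu$, the limit is half the Mabuchi K-energy. Thus Donaldson's quantization of the K-energy holds on all of $\mathcal E^1$.

Next let $\Theta$ be a Kähler form and take $\mu=\Theta^n/((2\pi)^nn!)$. Let $T_k(\varphi)$ be the holomorphic torsion of $(L,h_0e^{-\varphi})^k\otimes F$, normalized as in [Kö]. It is the derivative at $0$ of $\sum_q(-1)^{q+1}q\operatorname{Tr}(\Box^q)^{-s}$, with kernels omitted.

**Theorem B.** *For every $\varphi\in C^\infty(X)$, with $u=P\varphi$,*
$$T_k(\varphi)=\frac{rVk^n}{n!}\Big[k\big(E(u)-E(\varphi)\big)+E^\alpha(u)-E^\alpha(\varphi)\Big]+\frac{rk^n}{2\,n!}\int_X\log\Big(\frac{k^n\omega_u^n}{\Theta^n}\Big)\omega_u^n+o(k^n).$$

If $\omega_\varphi\ge0$, the bracket vanishes. So the Bismut–Vasserot formula holds for every smooth semipositive metric on an ample bundle, however its curvature degenerates.

Now let $\mathcal X$ be a regular integral scheme, projective and flat over $\mathbb Z$, of relative dimension $n$. Let $\mathsf L$ be an ample line bundle, $\mathsf F$ a vector bundle of rank $r$, and $\mathsf K$ the relative dualizing sheaf. We use the above notation on each component of $X=\mathcal X(\mathbb C)$, with all data invariant under conjugation.

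Metrize $\mathsf K$ by $|\eta|^2=i^{n^2}\eta\wedge\bar\eta/((2\pi)^n\mu)$, and write $\bar{\mathsf L}_u=(\mathsf L,h_0e^{-u})$. Arithmetic intersection numbers extend to $u\in\mathcal E^1$ by the usual change-of-metric formulas: each component adds $\frac{n+1}2VE(u)$ to $\bar{\mathsf L}_0^{n+1}$, and $\frac12VE^{c_1(\bar{\mathsf M})}(u)$ to $\bar{\mathsf M}\cdot\bar{\mathsf L}_0^n$. For $u$ of finite entropy put
$$A_k=\frac{rk^{n+1}}{(n+1)!}\bar{\mathsf L}_u^{n+1}+\frac{k^n}{n!}\Big(\det\bar{\mathsf F}-\frac r2\bar{\mathsf K}\Big)\cdot\bar{\mathsf L}_u^n,\qquad \rho=\frac{\omega_u^n}{n!\,\mu},\qquad v=\int_X\rho\,d\mu .$$

Let $\Gamma_k=H^0(\mathcal X,\mathsf L^k\otimes\mathsf F)$. Let $\mathbf B_k\subset\Gamma_k\otimes\mathbb R$ be the unit ball of the norm $\sup_X|s|e^{-k\varphi/2}$, and put $\hat\chi_k=\log(\operatorname{vol}\mathbf B_k/\operatorname{covol}\Gamma_k)$.

**Theorem C.** *Let $u=P\varphi$.*

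*(i) If $\varphi$ is continuous or lies in $\mathcal E^1$, and $u$ has finite entropy, then*
$$\widehat{\deg}\big(\Gamma_k,G_k(\varphi)\big)=A_k+\frac{rk^n}4\Big(nv\log\frac k{2\pi}+\int\rho\log\rho\,d\mu\Big)+o(k^n).$$

*(ii) There is a constant $c_{n,r}$, depending only on $n$ and $r$, such that for every smooth $\varphi$*
$$\hat\chi_k=A_k-\frac{rk^n}4\Big(nv\log(2\pi k)+\int\rho\log\rho\,d\mu\Big)+c_{n,r}\,rvk^n+o(k^n).$$

*(iii) Suppose in (ii) that some power $\mathsf L^a$ is generated by integral sections of sup norm less than $1$, as holds for arithmetically ample bundles. Then $\log\#(\Gamma_k\cap\mathbf B_k)$ has the same expansion as $\hat\chi_k$.*

The method for (ii) also treats Fekete configurations ($p=\infty$ below) and ensembles at any inverse temperature $p$.

**Theorem D.** *Let $X$ be connected, $F$ trivial and $\mu=\mathrm{MA}(0)$. Let $(s_i)$ be an orthonormal basis for $G_k(0)$. For $0<p\le\infty$ there is a constant $b_{n,p}$, depending only on $n$ and $p$, such that for every smooth $\varphi$, with $u=P\varphi$,*
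$$\begin{aligned}\log\Big\|\det(s_i(x_j))\,e^{-\frac k2\sum_j\varphi(x_j)}\Big\|_{L^p(\mu^{\otimes N})}={}&-\tfrac12kNE(u)+\tfrac12N\log N\\&+N\Big[\big(\tfrac14-\tfrac1p\big)\operatorname{Ent}(u)-\tfrac14J_{\operatorname{Ric}\mu}(u)+b_{n,p}\Big]+o(N).\end{aligned}$$

### 1.4. Method and scope

The main idea is to perturb the Kähler *class* by $O(1/k)$, so that the Bergman measure of a chosen smooth metric becomes a Monge–Ampère measure up to $O(k^{-2})$. There are two ways to do this. Shrinking the class gives a lower bound, by the convexity argument of [Bn, BF]. Enlarging it gives an upper bound, by convexity along Bergman geodesics as in [Do]. The two bounds meet because of a variational formula for the entropy, adapted from Berman [Be3] and Darvas–Zhang [DZ]. No spectral gap for $\varphi$ is needed.

We do not treat non-ample bundles, which are allowed at first order in [BB, BF], or orbifolds. The constants $c_{n,r}$ and $b_{n,p}$ are obtained as explicit limits and are not evaluated in closed form.

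## 2. Standard tools

For a Kähler form $\theta$, define $V_\theta$, $\mathrm{MA}_\theta$ and $E_\theta$ as above, with $\theta$ in place of $\omega$. A path $w_t$ is a *$\theta$-subgeodesic* if $(x,z)\mapsto w_{\operatorname{Re}z}(x)$ is $\theta$-psh. Constants $C,c>0$ are independent of $k$.

**(T1) Finite energy** [BEGZ, BBGZ, GZ]. Every $u\in\mathcal E^1$ is a decreasing limit of elements of $\mathcal H$, and $e^{-ku}$ is integrable for all $k$. If $u\le u'$ and $E(u)=E(u')$, then $u=u'$. For $u_i\in\mathcal E^1$ and smooth closed $\gamma_i$, the integrals
$$\int u_0\,\omega_{u_1}\wedge\dots\wedge\omega_{u_j}\wedge\gamma_1\wedge\dots\wedge\gamma_{n-j}$$
are finite and continuous along monotone sequences with limits in $\mathcal E^1$. The case of general $\gamma_i$ reduces to $\gamma_i=\omega$ by integration by parts and $\pm\gamma_i\le C\omega$.

**(T2) Energy and envelopes** [BB, BBGZ, Ch]. For bounded $\theta$-psh functions,
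$$E_\theta(w')-E_\theta(w)\le\int(w'-w)\,\mathrm{MA}_\theta(w).\tag{1}$$
The functional $E_\theta$ is convex along bounded subgeodesics. Two smooth $\theta$-Kähler potentials are joined by a Lipschitz subgeodesic, the weak geodesic, along which $E_\theta$ is affine. The $\theta$-psh envelope of a continuous function $g$ has its Monge–Ampère measure carried by the set where it equals $g$.

**(T3) Direct images** ([Bn]; [MT] in higher rank). Suppose the pullback of $L^k\otimes F\otimes K_X^{-1}$ to $X\times U$, with $U\subset\mathbb C$ open, has a smooth Nakano semipositive metric. Then $-\log\det$ of the induced $L^2$ form on $H_k$ is subharmonic on $U$.

**(T4) Bergman expansion** [MM1, §4.1]. Let $\psi\in\mathcal H$, and use the volume form $\omega_\psi^n/n!$. Then the Bergman measure of total mass $N$ equals
$$rk^n\frac{\omega_\psi^n}{n!}+k^{n-1}\Big(c_1(F,h_F)+\frac r2\operatorname{Ric}\omega_\psi\Big)\wedge\frac{\omega_\psi^{n-1}}{(n-1)!}+O(k^{n-2})$$
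in every $C^l$ norm, uniformly in compact smooth families of data.

We record some consequences. The differential of $J_\gamma$ at $\psi\in\mathcal H$ is the signed measure
$$J_\gamma'(\psi)=V^{-1}\big(n\gamma\wedge\omega_\psi^{n-1}-\bar\gamma\,\omega_\psi^n\big).$$
It is linear in $\gamma$ and vanishes for $\gamma=\omega_\psi$. Direct expansion gives
$$\mathrm{MA}_{\omega+t\gamma}(\psi)=\mathrm{MA}(\psi)+tJ_\gamma'(\psi)+O(t^2),\qquad E_{\omega+t\gamma}(u)=E(u)+tJ_\gamma(u)+O(t^2).\tag{2}$$
For smooth $u$, the second formula follows by integrating the first. For $u\in\mathcal E^1$ we define $E_{\omega+t\gamma}(u)$ by multilinear expansion, and the formula persists by (T1). Its error is uniform on $\{u\le0,\ E(u)\ge-C\}$, because every integral in the expansion is $O(|E(u)|)$.

Put $f_\psi=\log(\mathrm{MA}(\psi)/\mu)$. Then $\operatorname{Ric}\omega_\psi=\operatorname{Ric}\mu-dd^cf_\psi$, and the differential of $\operatorname{Ent}$ at $\psi$ is $J'_{dd^cf_\psi}(\psi)$. Applying (T4) to the metric $h_Fe^{-f_\psi}$ and dividing by $N$ gives
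$$\beta_k(\psi)=\mathrm{MA}(\psi)+k^{-1}J'_{\alpha+\frac12dd^cf_\psi}(\psi)+O(k^{-2}).\tag{3}$$

Set $\ell_k=\mathcal L_k+\operatorname{Ent}(0)/(2k)$. Its differential is $\beta_k$. Integrating (3) along $t\psi$ gives the known smooth case of Theorem A:
$$k\big(\ell_k(\psi)-E(\psi)\big)\to\tfrac12\operatorname{Ent}(\psi)+J_\alpha(\psi)\qquad(\psi\in\mathcal H).\tag{4}$$

Theorem A is unchanged by scaling $\mu$. In §§3–4 we assume $\mu(X)=1$.

## 3. A variational formula for the entropy

Fix $u\in\mathcal E^1$. For $\psi\in\mathcal H$ and $b>0$ put
$$\chi=b\,\omega_\psi-dd^cf_\psi,\qquad \Lambda(\psi,b)=\operatorname{Ent}(\psi)+J_\chi(\psi)-J_\chi(u).$$
Neither changes when a constant is added to $\psi$.

**Lemma 1.** *For every $A>0$, we have $\sup\{\Lambda(\psi,b):\chi\ge A\omega\}\ge\operatorname{Ent}(u)$.*

*Proof.* We have
$$J_{\omega_\psi}(u)-J_{\omega_\psi}(\psi)=E(u)-E(\psi)-\int(u-\psi)\,\mathrm{MA}(u),$$
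$$J_{dd^cf_\psi}(u)-J_{dd^cf_\psi}(\psi)=\int f_\psi\,\mathrm{MA}(u)-\operatorname{Ent}(\psi).$$
For smooth $u$, both sides of each identity vanish at $u=\psi$ and have the same differential in $u$. The general case follows from (T1). Hence
$$\Lambda(\psi,b)=b\big(E(\psi)-E(u)\big)+\int\big(f_\psi+b(u-\psi)\big)\,\mathrm{MA}(u).\tag{5}$$

Let $g$ be smooth with $\int e^gd\mu=1$. Choose $a\ge A$ such that $g/a$ is $\omega$-psh. For $b>a$ and $w\in\mathcal H$, the Aubin–Yau theorem [Ya] gives $\psi\in\mathcal H$ with
$$\mathrm{MA}(\psi)=e^{b\psi-(b-a)w}\mu .$$
For this $\psi$ we have $\chi=a\omega+(b-a)\omega_w\ge A\omega$.

The function $\psi'=(1-a/b)w+g/b$ is $\omega$-psh. By (1) and Jensen's inequality,
$$b\big(E(\psi')-E(\psi)\big)\le\log\int e^{b(\psi'-\psi)}\mathrm{MA}(\psi)=\log\int e^gd\mu=0.$$
So (5) gives
$$\Lambda(\psi,b)\ge b\big(E(\psi')-E(u)\big)+\int\big(bu-(b-a)w\big)\mathrm{MA}(u).$$
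As $w\downarrow u$, the right side tends to
$$b\Big(E\big(u+\tfrac1b(g-au)\big)-E(u)\Big)+a\int u\,\mathrm{MA}(u).$$
As $b\to\infty$, this tends to $\int g\,\mathrm{MA}(u)$. The supremum of the last quantity over all such $g$ is $\operatorname{Ent}(u)$. ∎

## 4. Proof of Theorem A

Adding a constant, assume $\varphi\le-1$. In both cases of the theorem, $u=P\varphi$ lies in $\mathcal E^1$, and $u=\varphi$ almost everywhere for $\mathrm{MA}(u)$.

### 4.1. Two Kähler classes

Fix $m$ such that the curvatures of $F$ and $F\otimes K_X^{-1}$ lie between $-m\omega$ and $m\omega$ in the Nakano sense. For any weight $w$ write
$$\mathrm{FS}_k(w)=\frac1k\log\Big(\frac1N\sum_i|s_i|^2\Big),\qquad (s_i)\text{ an orthonormal basis for }G_k(w).$$
For large $k$ this function is smooth and $(1+m/k)\omega$-psh, by the Poincaré–Lelong inequality for the section $(s_i)$ of $(L^k\otimes F)^{\oplus N}$. Also
$$\beta_k(w)=e^{k(\mathrm{FS}_k(w)-w)}\mu .\tag{6}$$

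Choose $A$ with $\frac A2\omega\pm\alpha\ge(m+1)\omega$. Fix $(\psi,b)$ with $\chi\ge A\omega$, normalized so that $\psi\ge0$. Write $\Lambda=\Lambda(\psi,b)$ and define
$$\gamma_\pm=\alpha\pm\tfrac12\chi,\qquad\theta_\pm=\omega+\gamma_\pm/k .$$
Thus $\pm\gamma_\pm\ge(m+1)\omega$. For large $k$, the forms $\theta_\pm$ and $\theta_\pm+dd^c\psi$ are Kähler.

Put $\psi_k=\mathrm{FS}_k(\psi)$. By (3) and (6), $\psi_k=\psi+f_\psi/k+O(k^{-2})$ in $C^2$. Both $\gamma_-$ and $\gamma_++dd^cf_\psi$ differ from $\alpha+\frac12dd^cf_\psi$ by a multiple of $\omega_\psi$. Hence (2) and (3) give the key identity
$$\beta_k(\psi)=\big(1+O(k^{-2})\big)\,\mathrm{MA}_{\theta_-}(\psi)=\big(1+O(k^{-2})\big)\,\mathrm{MA}_{\theta_+}(\psi_k).\tag{7}$$

### 4.2. The lower bound

Write $\theta=\theta_-$. We first show that every bounded $\theta$-psh function $w<0$ satisfies
$$\ell_k(w)-\ell_k(\psi)\ge(1+Ck^{-2})\big(E_\theta(w)-E_\theta(\psi)\big),\tag{8}$$
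with $C$ independent of $w$.

By decreasing approximation we may assume that $w$ is a smooth $\theta$-Kähler potential. Let $w_t$ be the weak $\theta$-geodesic from $\psi$ to $w$. With the weight $e^{-kw_t}$, the curvature of $L^k\otimes F\otimes K_X^{-1}$ on the product of $X$ with a strip is at least $-\gamma_--m\omega\ge\omega$. After adding $\delta t^2$ to $w_t$, Richberg's theorem [Ri] approximates this weight locally uniformly by smooth weights of positive curvature. So (T3) shows that $\ell_k(w_t)$ is convex in $t$.

Convexity of $w_t$ in $t$ gives $\dot w_0\le w-\psi\le0$. Using (7),
$$\ell_k(w)-\ell_k(\psi)\ge\int\dot w_0\,\beta_k(\psi)\ge(1+Ck^{-2})\int\dot w_0\,\mathrm{MA}_\theta(\psi).$$
Since $E_\theta(w_t)$ is affine, (1) shows that the last integral is at least $E_\theta(w)-E_\theta(\psi)$. This proves (8).

The function $u$ need not be $\theta$-psh. The next lemma corrects this at negligible cost.

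**Lemma 2.** *For small $\varepsilon>0$ there are $(1-\varepsilon)\omega$-psh functions $u_\varepsilon\in\mathcal E^1$ with $u_\varepsilon\le u$. They increase almost everywhere to $u$ as $\varepsilon\downarrow0$, and $E(u)-E(u_\varepsilon)=o(\varepsilon)$.*

*Proof.* Take negative $w_j\in\mathcal H$ decreasing to $u$. Let $w_j'$ be the $(1-\varepsilon)\omega$-psh envelope of $w_j$. The measure $(\omega_{w_j'}-\varepsilon\omega)^n$ is carried by $\{w_j'=w_j\}$, and
$$\omega_{w_j'}^n-(\omega_{w_j'}-\varepsilon\omega)^n\le n\varepsilon\,\omega\wedge\omega_{w_j'}^{n-1}.$$
So (1) gives
$$0\le E(w_j)-E(w_j')\le\frac{n\varepsilon}V\int(w_j-w_j')\,\omega\wedge\omega_{w_j'}^{n-1}\le n(n+1)\varepsilon\,|E(w_j')| .$$
For small $\varepsilon$ it follows that $|E(w_j')|\le2|E(u)|$. Hence $w_j'$ decreases to some $u_\varepsilon\in\mathcal E^1$, and by (T1)
$$0\le E(u)-E(u_\varepsilon)\le\frac{n\varepsilon}V\int(u-u_\varepsilon)\,\omega\wedge\omega_{u_\varepsilon}^{n-1}\le C\varepsilon .$$
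As $\varepsilon\downarrow0$ the functions $u_\varepsilon$ increase. Their regularized limit is at most $u$ and has the same energy, so it equals $u$. By (T1), the last integral tends to $0$. ∎

Choose $m'$ with $\gamma_-\ge-m'\omega$, and take $\varepsilon=m'/k$. Then $(1-\varepsilon)\omega\le\theta$, so (8) holds for each $w_j'$, and in the limit for $u_\varepsilon$. By (2), (T1) and Lemma 2,
$$kE_\theta(u_\varepsilon)=kE(u)+J_{\gamma_-}(u)+o(1).$$
Also $\ell_k(\varphi)\ge\ell_k(u_\varepsilon)$ by monotonicity. Together with (8), (4) and (2), this gives
$$\begin{aligned}\liminf_k k\big(\ell_k(\varphi)-E(u)\big)&\ge J_{\gamma_-}(u)+\tfrac12\operatorname{Ent}(\psi)+J_\alpha(\psi)-J_{\gamma_-}(\psi)\\&=J_\alpha(u)+\tfrac12\Lambda.\end{aligned}\tag{9}$$
By Lemma 1, this proves Theorem A when $\operatorname{Ent}(u)=\infty$.

### 4.3. The upper bound

Assume $\operatorname{Ent}(u)<\infty$. Now write $\theta=\theta_+$ and $\varphi_k=\mathrm{FS}_k(\varphi)$.

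Choose a basis $(s_i)$ that is orthonormal for $G_k(\psi)$ and orthogonal for $G_k(\varphi)$, and write $G_k(\varphi)(s_i)=e^{-k\lambda_i}$. Since $\varphi\le\psi$, all $\lambda_i\le0$. Their mean is $\ell_k(\varphi)-\ell_k(\psi)$, which is bounded by (9). The path
$$w_t=\frac1k\log\Big(\frac1N\sum_ie^{kt\lambda_i}|s_i|^2\Big)$$
joins $\psi_k$ to $\varphi_k$. It is a $\theta$-subgeodesic, by the Poincaré–Lelong inequality and $\gamma_+\ge m\omega$. Its initial velocity is $\dot w_0=\sum\lambda_i|s_i|^2/\sum|s_i|^2\le0$, and $\int\dot w_0\,\beta_k(\psi)=\frac1N\sum\lambda_i$. Convexity of $E_\theta(w_t)$ and (7) give
$$E_\theta(\varphi_k)-E_\theta(\psi_k)\ge\int\dot w_0\,\mathrm{MA}_\theta(\psi_k)\ge\ell_k(\varphi)-\ell_k(\psi)-Ck^{-2}.$$
Since $\psi_k=\psi+f_\psi/k+O(k^{-2})$, we have
$$kE_\theta(\psi_k)=kE(\psi)+\operatorname{Ent}(\psi)+J_{\gamma_+}(\psi)+o(1).$$
With (4), this yields
$$k\ell_k(\varphi)\le kE_\theta(\varphi_k)-\tfrac12\operatorname{Ent}(\psi)-\tfrac12J_\chi(\psi)+o(1).\tag{10}$$

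It remains to estimate $E_\theta(\varphi_k)$. Since $\theta\ge\omega$, we can apply (1) at elements of $\mathcal H$ decreasing to $u$. By (T1),
$$E_\theta(\varphi_k)\le E_\theta(u)+\int(\varphi_k-u)\,\mathrm{MA}_\theta(u).\tag{11}$$
Expanding $(\omega_u+\gamma_+/k)^n$ gives
$$\mathrm{MA}_\theta(u)=\frac V{V_\theta}\mathrm{MA}(u)+\frac{\nu_k}k,\qquad0\le\nu_k\le C\sum_{j=0}^n\omega_u^j\wedge\omega^{n-j}.$$

Because $u=\varphi$ almost everywhere for $\mathrm{MA}(u)$, formula (6) gives
$$k\int(\varphi_k-u)\,\mathrm{MA}(u)=\operatorname{Ent}(u)-I_k,\qquad I_k=\int\log\frac{\mathrm{MA}(u)}{\beta_k(\varphi)}\,\mathrm{MA}(u)\ge0 .$$

To handle $\nu_k$, let $g\ge\varphi$ be continuous. The sub-mean value inequality on small balls gives $\varphi_k\le g+o(1)$ uniformly. Since $\varphi_k/(1+m/k)$ is $\omega$-psh, it follows that $\varphi_k\le Pg+o(1)$. Take $g=\varphi$ if $\varphi$ is continuous, and otherwise let $g\in\mathcal H$ decrease to $u$. We find that the $\varphi_k$ are uniformly bounded above and that $\limsup\varphi_k\le u$ pointwise. By (T1) and dominated convergence, $\int(\varphi_k-u)_+\,d\nu_k\to0$.

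Insert these facts and (2) into (10) and (11). We obtain
$$k\big(\ell_k(\varphi)-E(u)\big)+\frac V{V_\theta}I_k\le J_\alpha(u)+\operatorname{Ent}(u)-\tfrac12\Lambda+o(1).\tag{12}$$

Note that $V/V_\theta\ge\frac12$ for large $k$. Optimizing (9) and (12) over $(\psi,b)$ by Lemma 1 gives
$$\limsup_k\Big[k\big(\ell_k(\varphi)-E(u)\big)+\tfrac12I_k\Big]\le J_\alpha(u)+\tfrac12\operatorname{Ent}(u)\le\liminf_kk\big(\ell_k(\varphi)-E(u)\big).$$
This proves the limit formula and $I_k\to0$. Pinsker's inequality gives convergence in total variation. ∎

## 5. Proofs of Theorems B and C(i)

By Riemann–Roch, $N=\frac{rVk^n}{n!}(1+\bar\alpha/k+O(k^{-2}))$. So when the entropy is finite, Theorem A says
$$kN\mathcal L_k(\varphi)=\frac{rVk^n}{n!}\Big[kE(u)+E^\alpha(u)+\tfrac12\big(\operatorname{Ent}(u)-\operatorname{Ent}(0)\big)\Big]+o(k^n).\tag{13}$$

For smooth $\varphi$, Berman [Be1] proved that
$$u\in C^{1,1},\qquad\omega_u^n=\mathbf 1_S\,\omega_\varphi^n,\qquad\omega_\varphi\ge0\ \text{ on }S:=\{u=\varphi\}.\tag{14}$$
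In particular $\rho$ is bounded and the entropy is finite.

*Proof of Theorem B.* For large $k$ the higher cohomology vanishes. The anomaly formula [BGS], which requires no positivity, reads
$$kN\mathcal L_k(\varphi)-T_k(\varphi)+T_k(0)=\sum_{j=0}^n\frac{k^{j+1}}{(j+1)!}\sum_{i=0}^j\int\varphi\,\omega_\varphi^i\wedge\omega^{j-i}\wedge\mathrm{Td}(X,\Theta)\,\mathrm{ch}(F,h_F).$$
The right side is $\frac{rVk^n}{n!}(kE(\varphi)+E^\alpha(\varphi))+O(k^{n-1})$. For the positive metric $h_0$, the theorem of [BV] states that
$$T_k(0)=\frac{rk^n}{2\,n!}\int\log\Big(\frac{k^n\omega^n}{\Theta^n}\Big)\omega^n+o(k^n).\tag{15}$$
Adding the entropy term of (13) to (15) replaces $\omega$ by $\omega_u$. The theorem follows. ∎

*Proof of Theorem C(i).* By Yau's theorem, $\mu=\Theta^n/((2\pi)^nn!)$ for a conjugation-invariant Kähler metric $\Theta$. It induces the given metric on $\mathsf K$. Expanding the arithmetic Riemann–Roch theorem [GS] in $k$ gives
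$$\widehat{\deg}\big(\Gamma_k,G_k(0)\big)=A_k\big|_{u=0}+\tfrac12T_k(0)+O(k^{n-1}).$$
By (15), this is the assertion for $\varphi=0$.

Replacing $0$ by $\varphi$ adds $\frac12kN\mathcal L_k(\varphi)$, summed over the components of $X$. In (13), the two energy terms give the change in $A_k$, and the entropy term gives the change in $\frac{rk^n}4\int\rho\log\rho\,d\mu$. ∎

## 6. Localization

From now on $\varphi$ is smooth, and $X$ may be disconnected. We show that $H_k$ has a subspace of small relative codimension that is almost a direct sum of standard spaces of polynomials.

Pointwise norms now include the weight $e^{-k\varphi}$. Put $\|s\|^2=k^n\int|s|^2d\mu$ and $\|s\|_\infty=\sup|s|$.

Rescale a ball of radius $k^{-1/2}$ to unit size. In a suitable holomorphic frame, the metric and its inverse are then bounded in $C^1$, uniformly in $k$. Interior estimates for $\bar\partial$ give, for smooth sections,
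$$|s(x)|^2\le Ck^n\int_{B(x,k^{-1/2})}|s|^2d\mu+Ck^{-1}\|\bar\partial s\|_\infty^2 .\tag{16}$$
For holomorphic $s$, Cauchy's estimates also show that $|s|$ is $C\sqrt k\,\|s\|_\infty$-Lipschitz.

**Lemma 3.** *The open set $\Omega=\operatorname{int}(S)\cap\{\omega_\varphi>0\}$ has full measure for $\rho\mu$. For each compact $Q\subset\Omega$ there is $\psi\in\mathcal H$ with $\psi\le\varphi$ on $X$ and $\psi=\varphi$ near $Q$.*

*Proof.* We use the nondegeneracy argument from the obstacle problem. By (14), it suffices to show that a density point $x$ of $S$ with $\omega_\varphi(x)>0$ is interior to $S$.

The nonnegative $C^{1,1}$ function $g=\varphi-u$ is at most $C\operatorname{dist}(\cdot,S)^2$. Hence $\sup_{B(x,2t)}g=o(t^2)$. Suppose $g(y)>0$ for some $y\in B(x,t)$. For a fixed small $c>0$, the function $\varphi-c|z-y|^2$ is $\omega$-psh near $x$. Also $\omega_u^n=0$ on $U=B(y,t)\cap\{g>0\}$. By the comparison principle, $g-c|z-y|^2$ is positive somewhere on $\partial U$. Such a point lies on $\partial B(y,t)$, and $g\ge ct^2$ there. This is impossible for small $t$.

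For the second claim, take $\tau\in C_c^\infty(\Omega)$ with $0\le\tau\le1$ and $\tau=1$ near $Q$. For small $\varepsilon>0$, the function
$$\psi'=u-\varepsilon(1-\tau)(u-\min u+2)$$
is continuous and strictly $\omega$-psh on $X$, and smooth on $\Omega$. It is at most $u-\varepsilon$ on $\{\tau\le\frac12\}$. Richberg's theorem, in its relative form, gives $\psi\in\mathcal H$ with $|\psi-\psi'|\le\varepsilon$ and $\psi=\psi'$ on $\{\tau\ge\frac12\}$. ∎

**The model spaces.** Let $\mathcal P_d$ be the space of $\mathbb C^r$-valued polynomials of degree at most $d$ on $\mathbb C^n$. Its dimension is $rD_d$, where $D_d=\binom{n+d}n$. Let $\|P\|_2$ and $\|P\|_\infty$ be the Lebesgue norms of $|P(\zeta)|e^{-\pi|\zeta|^2/2}$. Put $R_d=\sqrt{d/\pi}$. The ball of radius $R_d$ has volume $d^n/n!\sim D_d$.

The reproducing kernel on the diagonal is $\sum_{j\le d}(\pi|\zeta|^2)^j/j!$. Thus $\|P\|_\infty\le\|P\|_2$. Chernoff's bound for the Poisson distribution gives
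$$|P(\zeta)|e^{-\pi|\zeta|^2/2}\le\|P\|_2\,e^{-\pi(|\zeta|-R_d)^2/2}\qquad(|\zeta|\ge R_d).$$
It follows that $\|P\|_2\le Cd^{n/2}\|P\|_\infty$ for large $d$.

Fix cutoffs $0\le\kappa_d\le1$ with $|d\kappa_d|\le2$, equal to $1$ for $|\zeta|\le R_d+d^{1/4}$ and supported in $|\zeta|<R_d':=R_d+d^{1/4}+1$. By the preceding estimates, there are $\varepsilon_d\to0$ such that
$$\|(1-\kappa_d)P\|_q+\|P\,\bar\partial\kappa_d\|_q\le\varepsilon_d\|P\|_\infty\le\varepsilon_d\|P\|_2\qquad(q=2,\infty).\tag{17}$$

At $x\in\Omega$, make an affine change of a chart to get coordinates $z$ centred at $x$ with $\omega_\varphi(x)=dd^c\pi|z|^2$. Choose a holomorphic frame $e$ of $L$ with $|e|^2=e^{-\pi|z|^2+O(|z|^3)}$, and a holomorphic frame of $F$ that is unitary at $x$. Define the smooth sections
$$f_{x,P}=(\kappa_dP)(\sqrt k\,z)\,e^k\qquad(P\in\mathcal P_d).$$
Fix $d$, put $\zeta=\sqrt k\,z$, and let $k\to\infty$. On $|\zeta|\le R_d'$,
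$$\text{the metric tends to }e^{-\pi|\zeta|^2}\mathrm{Id},\qquad k^n\mu\text{ tends to }\rho(x)^{-1}\,\mathrm{Lebesgue}.\tag{18}$$
The convergence is uniform for $x$ in compact subsets of $\Omega$.

**Proposition 4.** *Let $\Omega'\subset\Omega$ be open, let $\delta>0$, and let $\mathcal D\subset\mathbb N$ be infinite. There are a compact set $Q\subset\Omega'$ and a finite set $\mathcal D'\subset\mathcal D$ with the following property. For all large $k$ there are points $x_j\in Q$ and degrees $d_j\in\mathcal D'$ such that the spaces $Y_j=\{f_{x_j,P}:P\in\mathcal P_{d_j}\}$ have disjoint supports in $Q$, and:*

*(a) The sums $k^{-n}\sum_jD_{d_j}$ and $k^{-n}\sum_jD_{d_j}\log\rho(x_j)$ are within $\delta$ of $\int_{\Omega'}\rho\,d\mu$ and $\int_{\Omega'}\rho\log\rho\,d\mu$ respectively.*

*(b) There is a linear map $\Pi:Y=\bigoplus_jY_j\to H_k$ with $\|f-\Pi f\|\le\delta\|f\|$ and $\|f-\Pi f\|_\infty\le\delta\|f\|_\infty$.*

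*Proof.* Take $\delta'\ll\delta$. By Vitali's theorem, choose finitely many disjoint closed coordinate cubes in $\Omega'$, with union $Q$, such that:

- $\int_{\Omega'\setminus Q}\rho(1+|\log\rho|)\,d\mu<\delta'$;
- on each cube, $\omega_\varphi$ is within a factor $1+\delta'$ of the Euclidean form $dd^c\pi|z|^2$;
- on each cube, $\log\rho$ oscillates by less than $\delta'$.

Take $\psi$ as in Lemma 3. Let $\Pi$ be the orthogonal projection onto $H_k$ for the weight $k\psi$.

We use the "Swiss cheese" packing of [LL]. Given any unbounded set of radii, finitely many of them suffice for a periodic packing of $\mathbb C^n$ by disjoint balls with density greater than $1-\delta'$. Indeed, superimpose on a periodic packing a commensurable cubic lattice packing by much larger balls, and delete the old balls that meet new ones. This multiplies the uncovered proportion by a fixed factor less than $1$, up to an arbitrarily small error. Then iterate.

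Apply this to the radii $(1+\delta')R_d'$ with $d\in\mathcal D$ and $d\ge d_0$, where $d_0$ is chosen below. Scale the packing by $k^{-1/2}$, and keep the balls contained in each cube. Their centres and radii define $x_j$ and $d_j$. Each ball contains the support of its space $Y_j$. For large $d_0$, its $\rho\mu$-measure is $(1+O(\delta'))k^{-n}D_{d_j}$. This proves (a).

For (b), write $f=\sum_jf_{x_j,P_j}$ and $\varepsilon=\sup_{d\ge d_0}\varepsilon_d$. The constants below depend on $Q$ and $\psi$, but not on $d_0$ once $k$ is large. Norms for $\varphi$ are at most those for $\psi$, and the two agree on $Q$. So Hörmander's estimate for $\psi$, with (17) and (18), gives
$$\|f-\Pi f\|\le Ck^{-1/2}\|\bar\partial f\|\le C\varepsilon\Big(\sum_j\|P_j\|_\infty^2\Big)^{1/2}\le C\varepsilon\|f\|.\tag{19}$$

Fix $y\in X$ and $R\ge1$. Write $f=f'+f''$, where $f'$ collects the terms whose packing balls meet $B(y,Rk^{-1/2})$. There are at most $CR^{2n}$ such terms, since the balls are disjoint and have radius at least $k^{-1/2}$. Applying (19) to $f'$, and then (16) and (17), gives
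$$|(f'-\Pi f')(y)|\le CR^n\varepsilon\|f\|_\infty .$$
The kernel of $\Pi$, measured with the weight $k\psi$, is at most $Ck^ne^{-c\sqrt k\operatorname{dist}(x,y)}$ [MM2]. Hence
$$|(f''-\Pi f'')(y)|\le Ce^{-cR/2}\|f\|_\infty.$$
Choosing first $R$ and then $d_0$ large proves (b). ∎

## 7. Proofs of Theorem C(ii) and (iii)

Let $\sigma$ denote complex conjugation. The space $H_k^\sigma=\Gamma_k\otimes\mathbb R$ has real dimension $N\sim rvk^n$. Measure volumes in it, and in its subspaces, with the Euclidean norm $\|\cdot\|$. Define
$$c(d)=\frac1{2rD_d}\log\operatorname{vol}\{P\in\mathcal P_d:\|P\|_\infty\le1\},$$
where this volume is taken for the Euclidean norm $\sqrt2\,\|\cdot\|_2$.

**Proposition 5.** *The limit $c_{n,r}=\lim_dc(d)$ exists and is finite, and*
$$k^{-n}\log\operatorname{vol}\mathbf B_k\to r\int_X\rho\big(c_{n,r}-\tfrac12\log\rho\big)d\mu .$$

*Proof.* **Step 1: small codimension is negligible.** Take a maximal $ck^{-1/2}$-separated subset of $X$, with $c$ small. The real coordinates of the values of $s$ at these points, in unitary frames, define a linear map $\mathrm{ev}$ into a Euclidean space. The Lipschitz bound and (16) give
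$$\|s\|_\infty\le C|\mathrm{ev}(s)|_{\ell^\infty},\qquad|\mathrm{ev}(s)|_{\ell^2}\le C\|s\| .$$
By Vaaler's theorem [Va], every central section of a cube of side $1$ has volume at least $1$. Thus $\operatorname{vol}(\mathbf B_k\cap U)\ge C^{-q}$ for each subspace $U$ of dimension $q$.

On the other hand, $\mathbf B_k$ lies in a Euclidean ball of radius $C\sqrt N$. Its projection to $U$ therefore has volume at most $(CN/q)^{q/2}$. In particular $|\log\operatorname{vol}(\mathbf B_k\cap U)|\le CN$ for all $U$.

Let $W$ have codimension $q$. Among the sections of the symmetric convex body $\mathbf B_k$ parallel to $W$, the central one is the largest, by Brunn's theorem. Also $\mathbf B_k$ contains $(1-t)(\mathbf B_k\cap W)+t(\mathbf B_k\cap W^\perp)$ for $t=q/N$. These two facts and the preceding bounds for $U=W^\perp$ give
$$\big|\log\operatorname{vol}\mathbf B_k-\log\operatorname{vol}(\mathbf B_k\cap W)\big|\le q\log(CN/q).\tag{20}$$

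**Step 2: reduction to the model.** Choose a real-analytic function $g$ on $X$ such that $g-g\circ\sigma$ vanishes identically on no component. Put $\Omega'=\Omega\cap\{g>g\circ\sigma\}$. Then $\Omega'$ and $\sigma\Omega'$ are disjoint, and their union has full measure for $\rho\mu$.

Let $\mathcal D$ be an infinite set along which $c(d)$ tends to some $c_*\in[-\infty,\infty]$. Discard its small elements and apply Proposition 4. Let $W$ be the image of the real-linear map
$$(P_j)\longmapsto s=\Pi f+\sigma\Pi f,\qquad f=\sum_jf_{x_j,P_j}.$$
The sections $f$ and $\sigma f$ have disjoint supports. By (b), (17) and (18),
$$\|s\|_\infty=(1+O(\delta))\max_j\|P_j\|_\infty,\qquad\|s\|^2=(1+O(\delta))\sum_j\frac{2\|P_j\|_2^2}{\rho(x_j)}.$$
So the map is injective, and $W$ has codimension $O(\delta N)$ by (a). Moreover
$$\log\operatorname{vol}(\mathbf B_k\cap W)=\sum_j2rD_{d_j}\big(c(d_j)-\tfrac12\log\rho(x_j)\big)+O(\delta N).$$

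The left side is $O(N)$ independently of $\mathcal D$, so $c_*$ is finite. We may then assume $|c(d)-c_*|<\delta$ on $\mathcal D$. Use (a) and (20), and let first $k\to\infty$ and then $\delta\to0$. This proves the limit formula with $c_*$ in place of $c_{n,r}$. Its left side does not involve $\mathcal D$, so all subsequential limits of $c(d)$ coincide. ∎

Since $\|\cdot\|^2=k^nG_k(\varphi)$, we have
$$\hat\chi_k=\widehat{\deg}\big(\Gamma_k,G_k(\varphi)\big)-\tfrac n2N\log k+\log\operatorname{vol}\mathbf B_k .$$
Part (ii) follows from part (i), Proposition 5 and $N=rvk^n+O(k^{n-1})$.

For (iii), the module $\bigoplus_{k\ge0}\Gamma_k$ is finitely generated over the ring generated by the given small sections. Hence $\Gamma_k$ is spanned by sections of sup norm at most $Ce^{-ck}$. It therefore has a fundamental domain contained in $\eta_k\mathbf B_k$, where $\eta_k=CNe^{-ck}$. Comparing volumes gives
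$$(1-\eta_k)^N\le e^{-\hat\chi_k}\,\#(\Gamma_k\cap\mathbf B_k)\le(1+\eta_k)^N .$$
Both bounds tend to $1$. ∎

## 8. Proof of Theorem D

Here $r=1$ and $\mu(X)=1$, and constants may depend on $p$. Consider measurable maps $a:X\to\mathbb C^M$, with $N/2\le M\le N$, satisfying
$$|a|\le C,\qquad k^n\int aa^*\,d\mu\ge\tfrac14\,\mathrm{Id}.\tag{21}$$
Let $\Delta_j(a)$ be the $L^p(\mu^{\otimes j})$ norm of $|a(x_1)\wedge\dots\wedge a(x_j)|$, and put $\Delta=\Delta_M$.

**Lemma 6.** *Let $a$ and $a'$ satisfy (21).*

1. *We have $|\log\Delta(a)|\le CN$.*
2. *If $|a-a'|\le\delta$, then $|\log\Delta(a)-\log\Delta(a')|\le C\delta^cN$.*
3. *If $a'$ is obtained from $a$ by deleting $q$ coordinates, then $|\log\Delta(a)-\log\Delta(a')|\le Cq\log(CN/q)$.*

*Proof.* For a subspace $U\subset\mathbb C^M$ of dimension $j$, (21) gives $\int\operatorname{dist}(a,U)^2d\mu\ge c(M-j)/M$. Since $a$ is bounded, it follows that
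$$\|\operatorname{dist}(a,U)\|_{L^p}\ge\big(c(M-j)/M\big)^\nu,\qquad \nu=\max(\tfrac12,\tfrac1p).$$
Adding one point at a time, we obtain
$$\Delta_{M-q}(a)\le(CM/q)^{\nu q}\,\Delta(a).\tag{22}$$
The case $q=M$ and Hadamard's inequality prove part 1.

Put $t=\min(p,1)$, so that $\|\cdot\|_{L^p}^t$ is subadditive. Expand the determinant of $a'=a+(a'-a)$ by columns. By (22), with $\nu'=1+t\nu$ and $y=C\delta^{t/\nu'}M$,
$$\frac{\Delta(a')^t}{\Delta(a)^t}\le\sum_{q=0}^M\binom Mq\delta^{tq}\Big(\frac{CM}q\Big)^{t\nu q}\le\sum_{q=0}^M\Big(\frac yq\Big)^{\nu'q}\le\Big(\sum_{q\ge0}\frac{y^q}{q!}\Big)^{\nu'}=e^{\nu'y}.$$
The terms with $q=0$ are understood to be $1$. Exchanging $a$ and $a'$ proves part 2.

For part 3, one inequality follows from $\Delta(a')\le\Delta_{M-q}(a)$ and (22). For the other, Laplace expansion along the deleted coordinates gives $\Delta(a)^t\le\binom MqC^{tq}\Delta(a')^t$. ∎

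Take an $L^2(\mathbb C^n)$-orthonormal basis $(g_i)$ of the space $\kappa_d\,\mathcal P_d\,e^{-\pi|\zeta|^2/2}$, and define
$$b(d)=\frac1{D_d}\log\Big((D_d!)^{-1/p}\,\big\|\det(g_i(\zeta_j))\big\|_{L^p((\mathbb C^n)^{D_d})}\Big).$$
Let $\mathcal D$ be an infinite set along which $b(d)\to b_*\in[-\infty,\infty]$. Apply Proposition 4 with $\Omega'=\Omega$, and put $M=\dim Y$.

Evaluate sections in a measurable unitary frame of $L^k$. Let $a$ be the evaluation vector of a $\|\cdot\|$-orthonormal basis of $H_k$. Let $(f_i)$ be a union of orthonormal bases of the spaces $Y_j$, and put $a''=(f_i)$ and $a'=(\Pi f_i)$.

By (b) and (16), $\|f\|_\infty\le2\|\Pi f\|_\infty\le C\|f\|$ on $Y$. Hence $a$, $a'$ and $a''$ satisfy (21) with a constant independent of $\delta$, and $|a'-a''|\le C\delta$. The Gram matrix of $(\Pi f_i)$ has eigenvalues $1+O(\delta)$, and $\Pi Y$ has codimension $O(\delta N)$. So parts 2 and 3 of Lemma 6 give
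$$\log\Delta(a)=\log\Delta(a'')+O(\delta^cN).$$

The determinant of $a''$ vanishes unless exactly $D_{d_j}$ of the points lie in the support of $Y_j$, for each $j$. In that case it is a product of block determinants. There are $M!/\prod_jD_{d_j}!$ ways to assign the points to the blocks. So (18) gives
$$\log\Delta(a'')=\frac1p\log\frac{M!}{k^{nM}}+\sum_jD_{d_j}\Big[b(d_j)+\big(\tfrac12-\tfrac1p\big)\log\rho(x_j)\Big]+o(N).$$
This also holds for $p=\infty$, with $1/p=0$.

Part 1 of Lemma 6 forces $b_*$ to be finite. We have $N\sim vk^n$ and $v^{-1}\int\rho\log\rho\,d\mu=\log v+\operatorname{Ent}(u)$. Using (a) and Stirling's formula, and letting $\delta\to0$ as in §7, we get
$$\frac1N\log\Delta(a)\to\tfrac12\log v+b_*-\tfrac1p+\big(\tfrac12-\tfrac1p\big)\operatorname{Ent}(u).$$
The left side does not involve $\mathcal D$. So $b(d)$ converges, and $b_{n,p}=\lim_db(d)-1/p$ depends only on $n$ and $p$.

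Finally, a change of basis shows that the left side in Theorem D equals
$$-\tfrac12kN\mathcal L_k(\varphi)+\tfrac12N\log k^n+\log\Delta(a).$$
Theorem A, with $\alpha=\frac12\operatorname{Ric}\mu$ and $\operatorname{Ent}(0)=0$, completes the proof. ∎
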